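\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{introtheorem}{Theorem}
\newtheorem*{slope}{Slope Estimate}
\newtheorem*{moving}{Moving Lemma}
\newtheorem*{weight}{Weight Proposition}
\newtheorem*{patch}{Patch Lemma}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prb}{\mathbf{P}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\MA}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Cost}{Cost}

\title{The endpoint multilinear Kakeya estimate for $C^{1,\alpha}$ curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract} We prove the endpoint multilinear Kakeya estimate, with no loss, for tubes around $C^{1,\alpha}$ curves, for every $\alpha>0$. The estimate was known for $\alpha=1$, and in dimensions three and higher it is false for $\alpha=0$. The proof rebuilds a Monge--Amp\`ere potential along a sequence of scales.
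\end{abstract}
\maketitle

Bennett, Carbery, and Tao \cite{BCT} conjectured a sharp bound for the overlap of $n$ transverse families of tubes in $\R^n$ and proved it away from the endpoint. Guth \cite{G1} proved the endpoint case by the polynomial method. This paper asks how far the tubes in Guth's theorem can be bent.

The polynomial method allows algebraic curves of bounded degree \cite{BG,Z}. Tao \cite{T} treated $C^2$ curves away from the endpoint and conjectured that the endpoint holds too. His conjecture was recently proved by He and Jian \cite{HJ} and, independently, by Brazitikos and Carbery \cite{BC}. Both proofs use optimal transport, and the result in \cite{HJ} covers $C^{1,1}$ curves. In the other direction, for $n\ge3$ the endpoint estimate fails if we assume only that the tangents lie in narrow cones around the axes \cite[Proposition 3.1]{HJ}. (Such a failure was announced earlier by Cs\"ornyei and Jones.) Between these two cases, estimates were known only with a loss that grows as the tubes get thinner; see for instance \cite{G2}. Our first theorem removes the loss in the whole H\"older range.

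\begin{introtheorem} Let $n\ge2$ and $0<\alpha,\delta\le1$. For $1\le j\le n$, let $\Gamma_j$ be a finite collection of unit speed curves in $\R^n$, of length at most $1$, obeying
$$|\gamma'(s)-\gamma'(t)|\le A|s-t|^\alpha .$$
Let $T_\gamma$ be the $\delta$-neighborhood of $\gamma$. Suppose that $|\det(\gamma_1'(t_1),\dots,\gamma_n'(t_n))|\ge\theta>0$ whenever $\gamma_j\in\Gamma_j$ and the points $\gamma_j(t_j)$ lie within $\delta$ of a common point. Then
$$\int\Big[\prod_{j=1}^n\sum_{\gamma\in\Gamma_j}\chi_{T_\gamma}\Big]^{\frac1{n-1}}\le C(n,\alpha,A,\theta)\,\delta^n\prod_{j=1}^n|\Gamma_j|^{\frac1{n-1}} .$$
\end{introtheorem}

In fact, the tangents do not have to be H\"older continuous with any exponent.

\begin{introtheorem} There is a number $\xi=\xi(n)\in(0,1)$ so that Theorem 1 remains true, with a constant $C(n,A,\theta)$, when the H\"older condition is replaced by
$$|\gamma'(s)-\gamma'(t)|\le A\exp\Big(-\big(\log\tfrac1{|s-t|}\big)^{1-\xi/2}\Big).$$
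\end{introtheorem}

Theorem 2 implies Theorem 1. For straight tubes it gives back Guth's theorem by scaling, except that we do not track the dependence on $\theta$. We have not been able to find the exact modulus of continuity at which the estimate breaks down.

Here is the difficulty. The proof in \cite{HJ}, which adapts an argument of Serre \cite{S}, finds a convex function $\phi$ with a prescribed Hessian determinant, and integrates $D^2\phi(\gamma',\gamma')$ along each curve. For $C^{1,\alpha}$ curves this integral is unbounded. If $\phi=|x_2|$, for example, the curve pays for its slope every time it crosses the hyperplane $x_2=0$. We could start again with a new potential whenever the curves stop looking straight. But this loses a constant factor each time, and it has to be done about $\log\log(1/\delta)$ times.

The main new step is a way to start again with almost no loss. The trouble comes from large gaps between the eigenvalues of the Hessian. We split the potential into blocks along these gaps, adjust each block separately, and put the blocks back together with much smaller gaps. The last operation loses a certain amount of mutual information. We show that whenever this loss is significant, waiting for a few more scales produces a comparable gain. So there is always a good moment to reassemble.

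Several ingredients are familiar. We prove the estimate by factoring a density, as in \cite{G1,CHV}. Induction on scales with summable losses was used for the nonlinear Brascamp--Lieb inequality in \cite{BBBCF}. The splitting into blocks is related to the way that Brenier's map degenerates to Knothe's map \cite{CGS}.

Section 1 gives a tool for modifying convex functions. Section 2 states the proposition that we prove by induction, and deduces Theorem 2 from it. The remaining sections carry out the inductive step. Unless we say otherwise, $C$ and $c$ denote positive constants depending only on $n$.

\section{Moving Monge--Amp\`ere mass}

The Monge--Amp\`ere measure of a convex function $\psi$ on $\R^d$ is $\MA\psi(U)=|\partial\psi(U)|$. We use the following standard facts \cite{F,V}. The measure $\MA\psi$ is weakly continuous under locally uniform convergence, and it increases when we add a convex function to $\psi$. Its absolutely continuous part is the determinant of the absolutely continuous part of $D^2\psi$. By Brenier's theorem, for any compactly supported probability density $\rho$ there is a $1$-Lipschitz convex $\psi$ with $\MA\psi\ge c\rho$. We also use Minkowski's inequality, that $\det^{1/d}$ is concave on positive semidefinite matrices, and Hadamard's inequality, $\prod_jH(v_j,v_j)\ge\det(v_1,\dots,v_d)^2\det H$.

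Comparing slopes with difference quotients gives the next estimate.

\begin{slope} Let $I$ be a compact interval and $I'$ its open $m$-neighborhood. If $g$ and $\tilde g$ are convex and $|g-\tilde g|\le a$ on $I'$, then $\tilde g''(I)\le g''(I')+4a/m$.
\end{slope}

We define the \emph{height} of a move from $y$ to $x$ to be the largest value of $\psi(x)-\psi(y)-p\cdot(x-y)$ over $p\in\partial\psi(y)$. It is at most $2\operatorname{Lip}(\psi)|x-y|$.

\begin{moving} Let $\psi$ be a Lipschitz convex function on $\R^d$. Suppose that $\mu$ is obtained from a measure bounded by $\MA\psi$ through a compactly supported transport plan, all of whose moves have height at most $a>0$. Let $0<\eps<1$ and $k\in\mathbb N$. Then there are a convex function $\tilde\psi$ and a positive measure $\nu$ with
$$|\tilde\psi-\psi|\le2ak,\qquad\MA\tilde\psi\ge(1-\eps)\mu-\nu,\qquad|\nu|\le(1-\eps)^{k-1}|\mu| .$$
\end{moving}

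Since $\tilde\psi-\psi$ is bounded, the two functions have the same Lipschitz constant.

\begin{proof} By compactness and weak continuity, we may assume that $\mu=\sum\mu_i\delta_{x_i}$ is a finite sum, if we allow moves of height $2a$. Let $\psi^*$ be the Legendre transform, and set $c_i(p)=\psi^*(p)+\psi(x_i)-p\cdot x_i$. This is a convex function with minimum $0$, and it is infinite outside a ball. By hypothesis, for each set $S$ of indices,
\begin{equation}\label{hall}
|\{p:\ c_i(p)\le2a\text{ for some }i\in S\}|\ge\mu(S).
\end{equation}
Choose $u_i\in[0,2ak]$ to minimize
$$\int\max\big(0,\max_i(u_i-c_i(p))\big)\,dp-(1-\eps)\sum_i\mu_iu_i .$$
Let $U_i$ be the set where the integrand equals $u_i-c_i$. Two of these sets overlap in measure zero, since $c_i-c_{i'}$ is a non-constant affine function. If $u_i>0$, then $\{c_i=u_i\}$ also has measure zero. Varying $u_i$, we find that $|U_i|\ge(1-\eps)\mu_i$ if $u_i<2ak$, and that $|U_i|\le(1-\eps)\mu_i$ if $u_i>0$.

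Let $S_l=\{i:u_i\ge2al\}$ for $l\ge1$. If $i\in S_{l+1}$ and $c_i(p)\le2a$, then the integrand at $p$ is at least $2al$, so $p\in U_{i'}$ for some $i'\in S_l$. By \eqref{hall}, $\mu(S_{l+1})\le(1-\eps)\mu(S_l)$. Hence $\mu(S_k)\le(1-\eps)^{k-1}|\mu|$.

Define $\tilde\psi$ by $\tilde\psi^*(p)=\max(\psi^*(p),\max_i(p\cdot x_i-\psi(x_i)+u_i))$. Then $0\le\psi-\tilde\psi\le2ak$ and $U_i\subset\partial\tilde\psi(x_i)$. We take $\nu$ to be the part of $\mu$ indexed by $S_k$.
\end{proof}

\section{Weights for curves}

We will choose $\xi=\xi(n)<1/10$ in Section 6. For a small number $r$, write
$$L=\log(1/r),\qquad\omega=\exp(-L^{1-\xi}),\qquad K=\exp(L^{1/2}).$$
Let $V_j$ be the set of vectors $v$ with $v\cdot e_j=1$ and $|v-e_j|\le(100n)^{-1}$. A \emph{$j$-line} is a map $\ell(t)=x+tv$ with $v\in V_j$. Fix $A_2<\infty$, and fix any $r_0$ that is small enough in terms of $n$. A \emph{$j$-curve} is a $C^2$ map $\gamma:\R\to\R^n$ with $\gamma'\in V_j$ and $|\gamma''|\le A_2$, such that for every $r\le r_0$,
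$$|\gamma'(s)-\gamma'(t)|\le\omega(r)\quad\text{when }|s-t|\le10nr .$$
The number $A_2$ serves only to start the induction. No estimate will depend on it.

For a convex function $\phi$, we define $\Cost(\phi,\ell,U)=(\phi\circ\ell)''(\ell^{-1}(U))$. The next proposition says that any weights which a convex function gives to lines can also be given to curves, at nearly the same cost.

\begin{weight} Let $Q$ be a cube of side $r\le r_0$, in any orientation, and let $Q^+$ be its $r/K$-neighborhood. Let $X$ be a random point of $Q$ with density $\rho$. Let $\phi$ be a $K$-Lipschitz convex function on $\R^n$, and let $f\ge0$ obey $f\rho\le\MA\phi$. Then there are Borel functions $q_1,\dots,q_n\ge0$, vanishing off $Q$, with the following properties.

(A) For a constant $C_1=C_1(n)$,
$$\E\log\Big(\frac{q_1\cdots q_n}{\rho}(X)+e^{-L^2}\Big)\ge\E\log\big(f(X)+e^{-L^2}\big)-C_1-L^{-\xi/2}.$$

(B) Suppose that $\gamma$ is a $j$-curve, $\ell$ is a $j$-line, and $|\gamma(t)-\ell(t)|\le rK^{-5}$ whenever $\gamma(t)$ is within $r$ of $Q$. Then
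$$\int q_j(\gamma(t))\,dt\le\Cost(\phi,\ell,Q^+)+K^{-1}.$$
\end{weight}

In (B) we can assume that $\gamma(t_0)\in Q$ for some $t_0$. Let $\ell_0$ be the tangent line at $t_0$. Then $|\gamma-\ell_0|\le Cr\omega$ for $|t-t_0|\le10nr$, so $\ell_0$ is one possible choice of $\ell$.

\begin{proof}[Proof of Theorem 2] In this proof, constants may depend on $A$ and $\theta$. We cut each curve into boundedly many arcs, each with tangents in a cap of radius $c(n)\theta$. Since $x^{1/(n-1)}$ is subadditive, it is enough to treat one cap from each family. If these caps contribute to the integral, then their centers have determinant at least $\theta/2$ in absolute value. We apply the linear map taking the centers to $e_1,\dots,e_n$. Then we write each arc as a graph, extend it by its tangent lines, and mollify at scale $\delta$. This gives $j$-curves, with $r_0$ depending only on $n,A,\theta$. Each old tube lies in the $C\delta$-neighborhood of a $j$-curve, and it meets boundedly many cubes of a grid with side $r_0$. By H\"older's inequality, it is enough to treat one cube $Q$.

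Let $F_j=\sum_{\Gamma_j}\chi_{T_\gamma}$ and $S=\int_Q\prod F_j^{1/(n-1)}$, and let $\rho=S^{-1}\prod F_j^{1/(n-1)}$ on $Q$. We apply the proposition with $\phi$ given by Brenier's theorem and $f=c$. By (A) and Jensen's inequality, $\E(\prod q_j/\rho)^{1/n}\ge c$. By (B), the integral of $q_j$ along any $j$-curve is at most $4$. Each tube is swept out by translates of its $j$-curve, so $\int F_jq_j\le C\delta^{n-1}|\Gamma_j|$. Therefore
$$cS^{\frac{n-1}n}\le\int_Q\prod_j(F_jq_j)^{1/n}\le C\delta^{n-1}\prod_j|\Gamma_j|^{1/n}.\qedhere$$
\end{proof}

Here is how we will check (B). Let $I$ be the interval on which $\ell_0$ is within $r/(4K)$ of $Q$. It contains $\gamma^{-1}(Q)$. If $g$ is convex and $|g-\phi\circ\ell_0|\le CrK^{-4}$ for $|t-t_0|\le10nr$, then the Slope Estimate with $m=r/(8K)$ gives
\begin{equation}\label{check}
g''(I)\le\Cost(\phi,\ell,Q^+)+K^{-1}.
\end{equation}

We can now prove the proposition when $A_2r\le K^{-5}$, which is true for all sufficiently small $r$. Let $\phi_\sigma$ be a mollification of $\phi$ at a very small scale $\sigma$, and let $q_j=\chi_Q\min_{v\in V_j}D^2\phi_\sigma(v,v)$. Hadamard's inequality gives $\liminf_{\sigma\to0}\prod q_j\ge cf\rho$ almost everywhere, so (A) follows from Fatou's lemma. This fixes $C_1$. For (B), we apply \eqref{check} to $g=\phi_\sigma\circ\gamma+KA_2(t-t_0)^2$.

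For the rest of the paper, we fix $Q,\rho,\phi,f$, and we assume that the proposition holds for all cubes of side at most $r/2$.

\section{Smoothing the potential}

We dilate space so that $Q$ has side $\bar r=\omega^{-1/2}$, and we rescale $\phi$ so as to keep its gradient. Costs are unchanged. From now on, lengths are measured in the new units. The numbers $L,\omega,K$ keep their values. Let
$$\eps=L^{-10},\qquad N=n+2 .$$
An error is \emph{negligible} if its total mass is at most $e^{-L^4+O(L)}$. We always use the Moving Lemma with $k=\lfloor\eps^{-2}/2\rfloor$ and $|\mu|\le e^{O(L)}$. So it changes the function by at most $\eps^{-2}a$, and its error is negligible.

Let $Z$ be independent of $X$, with density $\zeta$ proportional to $e^{-\eps|z|}$. Let $Y=X+Z$, and let $\rho_Y$ be the density of $Y$.

\begin{lemma}\label{smooth} There is a smooth convex function $\Phi$, with $|\Phi-\phi|\le C\bar rK^{-4}$ within $20n\bar r$ of $Q$, whose Hessian $H$ obeys $e^{-L}\le H\le e^L$ and
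\begin{gather}
H(y)\le(1+C|x-y|)^NH(x),\label{harnack}\\
\det H(Y)\ge(1-C\eps)\,\rho_Y(Y)\,\E\big[f(X)+e^{-L^2}\,\big|\,Y\big].\label{det}
\end{gather}
Moreover, if $x$ and $x+u$ lie within $D\ge1$ of $x_0$, and $\|v\|^2=H(x_0)(v,v)$, then
\begin{equation}\label{third}
|H(x+u)(v,w)-H(x)(v,w)|\le CD^N|v|\,\|u\|\,\|w\| .
\end{equation}
\end{lemma}

\begin{proof} Let $\mu=(f\rho)*\zeta$. The part of $\mu$ coming from $|z|>\eps^{-2}$ is negligible. The Moving Lemma gives $\phi_1$ with $|\phi_1-\phi|\le2K\eps^{-4}$ and $\MA\phi_1\ge(1-\eps)\mu-\nu$, where $\nu$ is negligible. Let $\eta$ be the probability density proportional to $(1+|z|^2)^{-N/2}$, let $x_Q$ be the center of $Q$, and set
$$\Phi=\eta*\phi_1+K^{-4}|x-x_Q|^2/\bar r .$$
The bounds on $H$ and \eqref{harnack} follow from the shape of $\eta$. Since $|\nabla\eta|\le C\eta$, we have $|\partial_vH(u,w)|\le C|v|\sqrt{H(u,u)H(w,w)}$. This gives \eqref{third}, because $\partial_uH(v,w)=\partial_vH(u,w)$.

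Since $\mu(x-z)\ge e^{-\eps|z|}\mu(x)$, Minkowski's inequality gives
$$(\det H)^{1/n}\ge(1-\eps)\,\eta*\mu^{1/n}-(\eta*\nu)^{1/n}+e^{-L}\ge(1-C\eps)\mu^{1/n}+e^{-L}/2 .$$
Finally, $\mu(Y)=\rho_Y(Y)\E[f(X)|Y]$ and $\rho_Y\le1$. This proves \eqref{det}.
\end{proof}

\section{The patch lemma}

In this section we cut space into patches. On each patch, the eigenvalues of $H$ fall into widely separated blocks, and $\Phi$ splits into one function for each block. The walls of the patches have to follow the shape of $\Phi$, so that a line can afford to cross them.

Given an orthogonal splitting $\R^n=E_1\oplus\dots\oplus E_h$, we write $v_b$, $v_{<b}$, $v_{\ge b}$, and so on, for the components of $v$. Let $P=L^{\xi_0}$, where $\xi_0=\xi_0(n)<1/10$ is small.

\begin{patch} There is a set $\G$, lying within $\eps^{-2}$ of $Q$, with $\Prb(Y\notin\G)\le CL\eps$. It is covered by disjoint sets $\Omega$, called patches. Each patch comes with
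\begin{itemize}
\item a number $\kappa$ with $\eps^{-10}\le\kappa\le\exp(L^{1/4})$;
\item an orthogonal splitting $E_1\oplus\dots\oplus E_h$ and a dyadic grid adapted to it;
\item numbers $d_b=e^{O(L)}$ and $c_b>0$, and powers of two $\sigma_b\in[\eps^{-10},\kappa]$;
\item smooth functions $\psi_b(x_{\le b})$, defined on a product of balls $\mathcal B$ which has diameter at most $\kappa$ and contains the $1$-neighborhood of $\Omega$.
\end{itemize}
Let $\Pi_b$ be the Hessian of $\psi_b$ in $x_b$. A \emph{box} is a product of dyadic cubes, of side $\sigma_b$ in $E_b$, that meets $\G\cap\Omega$. A vector $v$ is \emph{$b$-flat} if $|v|\le2$, $|v_b|\ge1/(2n)$, and $|v_{<b}|\le\kappa^{-P/4}$. The following properties hold.

(i) Every box lies in $\Omega$. For each power of two $\sigma\in[e^{-L},e^L]$, the set $\G\cap\Omega$ is at distance at least $\eps\sigma$ from the walls of the grid of side $\sigma$.

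(ii) We have $d_b\ge\kappa^Pd_{b+1}$. On $\mathcal B$, we have $H(v,v)\ge\kappa^{-1}\sum d_b|v_b|^2$ and $\kappa^{-1}d_b\le\Pi_b\le\kappa d_b$. Over a distance $\eps$, $\Pi_b$ changes by a factor $1+O(\eps)$.

(iii) On $\mathcal B$, $\det H\le(1+\eps)\prod\det\Pi_b$. If $v$ is $b$-flat, then $\Pi_b(v_b,v_b)\le(1+\eps)H(v,v)$.

(iv) Inside a box, any move of $x_b$ has height at most $c_b$ for $\psi_b(x_{<b},\cdot)$.

(v) For each $b$-flat $v$ there is a length $l\in[1,\kappa]$, with $l\le\eps\sigma_{b'}$ for $b'>b$, so that for every $y$ in a box we have $y+tv\in\Omega$ for $|t|\le\eps l$, and
$$c_b\le\eps^6\,l\int_{|t|\le Cl}H(y+tv)(v,v)\,dt .$$
\end{patch}

\begin{proof} We find the blocks one at a time. Put $a_0=\eps^{-10}$, $P_n=P$, and $P_b=P_{b+1}^{n+2}$. Once $a_{b-1}$ is known, put
$$R_b=a_{b-1}^{2N+4},\qquad M_b=R_b^{P_b^n},$$
and let $\sigma_b$ be a power of two comparable to $a_{b-1}^2$. Stage $b$ starts with an affine space $F_b$ parallel to $(E_1\oplus\dots\oplus E_{b-1})^\perp$, and a region lying within $Ca_{b-1}$ of $F_b$. At stage 1, both of these are $\R^n$. Let $\pi_b$ be the orthogonal projection to $F_b$.

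\emph{Sections.} For $x\in F_b$ and $z$ parallel to $F_b$, let $\Delta_z(x)=\Phi(x+z)+\Phi(x-z)-2\Phi(x)$. Define
$$d(x)=\sup_z\frac{\Delta_z(x)}{\max(1,|z|/R_b)^{N+3}},\qquad S(x)=\{z:\ \Delta_z(x)\le d(x),\ |z|\le M_b\}.$$
The symmetric convex body $S(x)$ is a version of a Macbeath region. By \eqref{harnack}, the supremum is attained with $|z|\le CR_b^{N+3}$. So the inradius of $S(x)$ lies between $R_b$ and $CR_b^{N+3}$.

Subtracting the tangent plane at $x$ and using convexity, we see that
$$\Delta_z(y)\le\Delta_{2(y-x)}(x)+\Delta_{2z}(x).$$
Suppose $y-x\in\frac1{12}S(x)$. This inequality gives $d(y)\le Cd(x)$ and $\Delta_{2(x-y)}(y)\le d(x)/2$. Exchanging $x$ and $y$ then gives $d(x)\le Cd(y)$. Using both versions once more, we get $cS(x)\subset S(y)\subset CS(x)$.

\emph{Cells.} Now we make a Whitney decomposition. For a small constant $c$, take a maximal disjoint family of sets $x_i+c^2S(x_i)$. By the last paragraph, the sets $x_i+cS(x_i)$ cover $F_b$, and the sets $x_i+3cS(x_i)$ have bounded overlap. Pick $\lambda\in[1,2]$ at random. The $i$-th cell is the part of $x_i+\lambda cS(x_i)$ not covered by earlier cells. For this cell write $S_b=S(x_i)$ and $d_b=d(x_i)$, and let $|\cdot|_b$ be the norm with unit ball $S_b$. A point $x$ of the cell is \emph{deep} if $x+\eps S_b$ lies in the cell. Each point is deep with probability $1-O(\eps)$.

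Let $l_1\le l_2\le\dots$ be the semi-axes of the John ellipsoid of $S_b$. Let $k$ be the first index with $k=\dim F_b$ or $l_{k+1}>l_k^{P_b}$. Put $a_b=l_k$. Then $cR_b\le a_b\le M_b^{C/P}$. At any point $x$ of the cell, for unit vectors $u$,
\begin{equation}\label{axes}
H(u,u)\le C\Delta_u\le Cd_b|u|_b .
\end{equation}
If $u$ is in the span of the first $k$ axes, then $\Delta_{Ca_bu}\ge cd_b$, so \eqref{harnack} gives $H(u,u)\ge d_ba_b^{-N-3}$.

If $k=\dim F_b$, we stop. We put $h=b$ and let $E_h$ be parallel to $F_h$. The points of our region that project into the cell form a patch.

Otherwise, let $D_b=l_{k+1}$. Our choice of exponents gives
\begin{equation}\label{gap}
M_{b+1}^{cP^2}\le D_b\le M_b .
\end{equation}
Cut the cell into pieces with a randomly translated grid of side $M_{b+1}$. We now also require deep points to be $\eps M_{b+1}$ away from the walls of this grid. Pick a point $x_0$ in a piece. The restriction of $H(x_0)$ to $F_b$ has $k$ eigenvalues in $[d_ba_b^{-N-3},Cd_b]$, and by \eqref{axes} the others are at most $Cd_b/D_b$. Let $E_b$ be the span of the top $k$ eigenvectors, and let $F_{b+1}\subset F_b$ pass through $x_0$ orthogonally to $E_b$. By \eqref{axes}, the span of the long axes of $S_b$ makes an angle at most $D_b^{-1/3}$ with $F_{b+1}$. Hence
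\begin{equation}\label{norm}
c|u|/a_b\le|u|_b\le|u|/R_b\ \text{ for }u\in E_b,\qquad|u|_b\le CD_b^{-1/3}|u|\ \text{ for }u\parallel F_{b+1}.
\end{equation}
(The first half also holds when $b=h$.) So the piece lies within $Ca_b$ of $F_{b+1}$. The points of our region that project into the piece form a region for stage $b+1$.

At points of $F_{b+1}$ within $CM_{b+1}$ of $x_0$, \eqref{harnack}, \eqref{third} and \eqref{gap} show that $H|_{E_b}$ is within a factor $2$ of its value at $x_0$, and that
\begin{equation}\label{orth}
|H(v,w)|\le D_b^{-1/4}\sqrt{H(v,v)H(w,w)}\qquad\text{for }v\in E_b,\ w\parallel F_{b+1}.
\end{equation}

Give each patch a randomly translated dyadic grid. Let $\G$ be the set of points within $\eps^{-2}$ of $Q$ whose projections are deep at every stage, and which keep the distances required in (i). For some outcome of the random choices, $\Prb(Y\notin\G)\le CL\eps$. We keep only the patches that meet $\G$.

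\emph{The block functions.} Fix a patch. Move the origin to the projection on $F_h$ of one of its points. The patch lies within $Ca_h$ of the origin. Let $\mathcal B$ be the product of the balls of radius $a_h^2$, and let $\kappa=a_h^{10N}$. Then $\kappa^2\le M_h\le\dots\le M_1$, and $M_1\le\exp(L^{1/4})$ if $\xi_0$ is small. By \eqref{orth} and \eqref{harnack}, on $\mathcal B$ the form $H(v,v)$ is within a factor $\kappa/2$ of $\sum d_b|v_b|^2$. Also $d_{b+1}\le M_{b+1}^Cd_b/D_b\le\kappa^{-P}d_b$.

Write $H$ as a block matrix, and let $A_b=H_{b,<b}H_{<b,<b}^{-1}H_{<b,b}$, with $A_1=0$. The Schur complements $H_{b,b}-A_b$ obey
$$\det H=\prod_b\det(H_{b,b}-A_b),\qquad(H_{b,b}-A_b)(w,w)=\min_{u\in E_{<b}}H(u+w,u+w).$$
Suppose we move within $\mathcal B$ in a direction of $E_b$. By \eqref{third}, a block $H_{b',b''}$ with $b'<b$ changes by at most $\kappa^{C-P/2}\sqrt{d_{b'}d_{b''}}$. So up to errors $\kappa^{C-P/2}d_b$, the matrix $H_{b,b}$ depends only on $x_{\le b}$, and $A_b$ depends only on $x_{<b}$. We define
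$$\psi_b(x_{\le b})=\Phi(x_{\le b},0)-\tfrac12A_b(x_{<b},0)(x_b,x_b).$$
Then $\Pi_b$ equals $H_{b,b}-A_b$ up to a factor $1+O(\kappa^{-P/3})$. If $v$ is $b$-flat, then $H(v_{\le b},v_{\le b})$ equals $H(v,v)$ up to the same factor. Together with \eqref{harnack}, this proves (ii) and (iii).

On a box, $\Pi_b(x)\le Ca_{b-1}^NH(\pi_bx)|_{E_b}$. So a move by $z\in E_b$ from $x$ has height at most $Ca_{b-1}^N\Delta_z(\pi_bx)$. This proves (iv), with $c_b=Ca_{b-1}^Nd_b\sigma_b/R_b$. Here we used that boxes lie in $\Omega$, which we check next.

By \eqref{norm}, a point of $\G\cap\Omega$ stays in $\Omega$ after any displacement $w$ with $|w|\le\kappa$ and $|w_b|_b\le\eps/2$ for all $b$. A displacement inside a box has $|w_b|_b\le\eps/10$, which proves (i). For (v), let $l=1/(4|v_b|_b)$, so that $1\le l\le Ca_b$. The same criterion shows that $y+tv\in\Omega$ for $|t|\le\eps l$. Finally, for a large constant $C$, the vector $Clv_{\ge b}$ is outside $S(\pi_by)$ and shorter than $M_b$. Therefore
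$$cd_b\le l\int_{|t|\le Cl}H(\pi_b(y+tv))(v_{\ge b},v_{\ge b})\,dt\le Ca_{b-1}^N\,l\int_{|t|\le Cl}H(y+tv)(v,v)\,dt ,$$
by \eqref{orth} and \eqref{harnack}. Since $a_{b-1}^{2N}\sigma_b/R_b\le C\eps^{20}$, this proves (v).
\end{proof}

\section{Removing the noise}

For $y$ in a box $B=B_1\times\dots\times B_h$, we define the mass of block $b$ to be
$$m_b(y)=\int_{B_b}\det\Pi_b(y_{<b},x_b)\,dx_b=e^{O(L)}.$$
Let $\Prb[B]$ be the probability that $Y\in\G\cap B$. Inside an expectation, $B$ denotes the box containing $Y$.

\begin{lemma}\label{noise} There is a vector $z$ with $|z|\le\eps^{-2}$ so that, if we replace $Y$ by $X+z$, then $\Prb(Y\notin\G)\le L^{-4}$ and
\begin{equation}\label{start}
\E\Big[\chi_\G(Y)\log\frac{\prod_bm_b(Y)}{\Prb[B]}\Big]\ge\E\log\big(f(X)+e^{-L^2}\big)-C/L .
\end{equation}
\end{lemma}

\begin{proof} First take $Y=X+Z$. The function $\prod_b(\det\Pi_b/m_b)$ is a probability density on each box, as we see by integrating in the order $x_h,\dots,x_1$. By Gibbs' inequality, the left side of \eqref{start} is at least $\E[\chi_\G\log(\prod\det\Pi_b/\rho_Y)]$. By (iii), \eqref{det}, and Jensen's inequality, this is at least $\E[\chi_\G\log(f+e^{-L^2})]-C\eps$. Since $\E f\le CK^n$ and $\Prb(Y\notin\G)\le CL\eps$, Jensen's inequality lets us remove $\chi_\G$ at a price $1/L$.

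Now we condition on $Z$. Label $Y$ by its box if $Y\in\G$, and by an extra symbol otherwise. There are $e^{O(L)}$ labels. Replacing $\Prb[B]$ by $\Prb[B|Z]$ lowers the left side of \eqref{start} by at most the mutual information between the label and $Z$. Since $X$ and $Z$ are independent, this is at most the entropy of the label given $X$. By (i), with probability $1-O(L\eps)$ the label is the box containing $X$. So Fano's inequality bounds this entropy by $CL^2\eps$.

For each value of $Z$, the left side of \eqref{start} is $O(L)$. The values with $|z|>\eps^{-2}$ or $\Prb(X+z\notin\G)>L^{-4}$ have probability $O(L^{-5})$. So one of the other values obeys \eqref{start}.
\end{proof}

From now on $Y=X+z$.

\section{An entropy increment}

In this section we fix a patch $\Omega$, and we condition on $Y\in\G\cap\Omega$. We plan to divide the mass of each block among smaller and smaller cubes. The division in block $b$ may depend on fine information about $x_{<b}$, because these coordinates hardly change along a $b$-flat line. It may depend only on coarse information about $x_{>b}$.

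Let $\tau_0$ be the largest power of two below $\kappa^{-10}$, and let $\tau_k=\tau_{k-1}^{10}$. The \emph{level $i$ cubes} of $E_b$ are the dyadic cubes of side $\sigma_b$ if $1\le i\le b$, and of side $\tau_{i-b}$ if $i>b$. Let $Y_b^i$ be the level $i$ cube containing $Y_b$, and let $Y^i=(Y_1^i,\dots,Y_h^i)$. So $Y^1$ is the box $B$.

For an integer $s\ge h+2$, put $g_b=s+(h-b+1)(h+2)$ and $s'=g_1$. A \emph{plan} consists of such an integer $s$ and one of two endings. The ending specifies, for each $b$, a partition of $E_b$ into \emph{final cubes} and a partition of $E_{<b}$ into \emph{slots}.
\begin{itemize}
\item In the \emph{coarse ending}, final cubes and slots are dyadic cubes of side $\tau_s$.
\item In the \emph{fine ending}, final cubes are level $g_b$ cubes, and slots are products of level $g_b$ cubes.
\end{itemize}
Let $W_b$ be the final cube containing $Y_b$, let $W=W_1\times\dots\times W_h$, and let $U_b$ be the slot containing $Y_{<b}$. The plan assigns to $W_b$ the mass
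\begin{equation}\label{mu}
\mu_b=m_b\cdot\prod_{i<s}\Prb\big(Y_b^{i+1}\,\big|\,Y_{\ge b}^i,Y_{<b}^s\big)\cdot\Prb\big(W_b\,\big|\,Y_{\ge b}^s,U_b\big).
\end{equation}
Here $m_b$ is evaluated with $y_{<b}$ at the center of $U_b$. By (ii), it equals $(1+O(\eps))m_b(Y)$.

\begin{lemma}\label{entropy} Let $C_0=C_0(n)$ be given. If $\xi$ is small enough, there is a plan with $\tau_{s'}\ge\kappa^{-P/100}$ for which
$$\E\log\frac{\prod\mu_b}{\Prb(W)}-\E\log\frac{\prod m_b(Y)}{\Prb(B)}\ge\begin{cases}C_0-C\eps&\text{if the ending is coarse,}\\-L^{-2\xi}-C\eps&\text{if the ending is fine.}\end{cases}$$
\end{lemma}

\begin{proof} Write $\Ent$ for Shannon entropy. We define the gain at level $s$ by
$$G(s)=\sum_{i<s}\Big[\Ent(Y^{i+1}|Y^i)-\sum_b\Ent(Y_b^{i+1}|Y_{\ge b}^i,Y_{<b}^s)\Big].$$
Each bracket is non-negative, because $\Ent(Y^{i+1}|Y^i)=\sum_b\Ent(Y_b^{i+1}|Y_{\ge b}^i,Y_{<b}^{i+1})$. Up to $O(\eps)$, the quantity in the lemma equals
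\begin{equation}\label{value}
G(s)+\Ent(W|Y^s)-\sum_b\Ent(W_b|Y^s,U_b).
\end{equation}
For the coarse ending, the chain rule shows that \eqref{value} is exactly $G(s)$. For $s\le g\le s'$, consider the conditional mutual information
$$I_b(g)=\Ent(Y_b^g|Y^s,Y_{<b}^g)-\Ent(Y_b^g|Y^s,Y_{<b}^{s'})\ge0 .$$
For the fine ending, $\Ent(W|Y^s)\ge\sum_b\Ent(W_b|Y^s,Y_{<b}^{s'})$. So in this case \eqref{value} is at least $G(s)-\sum_bI_b(g_b)$.

The key point is that these losses turn into gains if we continue to level $s'$. The brackets with $i<s$ are at least as large in $G(s')$ as in $G(s)$. The brackets of $G(s')$ with $s\le i<g$ add up to at least
$$\Ent(Y^g|Y^s)-\sum_b\Ent(Y_b^g|Y^s,Y_{<b}^{s'})=\sum_bI_b(g).$$
Taking $g=g_b$, we get $G(s')-G(s)\ge I_b(g_b)$ for each $b$.

So if the fine ending at level $s$ does not work, then
$$G(s')+L^{-2\xi}\ge(1+1/h)\big(G(s)+L^{-2\xi}\big).$$
We start at $s=h+2$, and we keep replacing $s$ by $s'$. Within $C\xi\log L+C$ rounds, either the fine ending works, or $G(s)\ge C_0$ and the coarse ending works. At that point $\tau_{s'}\ge\kappa^{-CL^{C\xi}}$. This is at least $\kappa^{-P/100}$ if $\xi$ is small compared to $\xi_0$.
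\end{proof}

We fix such a plan in each patch. The constant $C_0$ will come from Section 8, and it does not depend on the plan.

\section{Refining the blocks}

Next we carry out the plan. A \emph{child} of a patch is a dyadic cube of side $\tau_s$ that meets $\G\cap\Omega$. For a line $\ell$ with direction $v$, we write $J(\Omega)=\int_{\ell^{-1}(\Omega)}H(v,v)\,dt$. We write $J$ for the same integral, taken over the part of $\ell$ within $K$ of $Q$.

\begin{lemma}\label{refine} Fix a patch and a block $b$. For each slot $u$ meeting the patch's projection, and each product $y$ of level $s$ cubes in $E_{>b}$, there is a convex function $\psi_{b,u,y}$ on $E_b$ with the following properties.

(a) It is $\kappa^3d_b$-Lipschitz, and it is bounded by $\kappa^4d_b$ on $\mathcal B$. Up to a negligible error, its Monge--Amp\`ere measure dominates the measure that spreads mass $(1-L\eps)\mu_b$ uniformly over each final cube. (We take $\mu_b=0$ for values of probability zero.)

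(b) Let $\ell$ be a line with a $b$-flat direction, and let $T$ be the set of times when $\ell$ is within $10n\tau_s$ of a child. The product $y(t)$ containing $\ell_{>b}(t)$ is locally constant on $T$. Suppose that $u$ is within $\eps/2$ of $\ell_{<b}(T)$, and that $w\in E_b$ has $|w|\le10n\tau_s$. Then the second derivative of $\psi_{b,u,y(t)}(\ell_b(t)+w)$ has mass at most $(1+C\eps)J(\Omega)+e(\Omega)$ on $T$. The errors $e(\Omega)$ do not depend on $u$ or $w$. For a fixed line, with one block chosen in each patch, they add up to at most $\eps J$.
\end{lemma}

\begin{proof} Start with $\psi_b(x_{<b},\cdot)$, where $x_{<b}$ is the center of $u$. Subtract its tangent plane at the center of the ball, and extend it to a Lipschitz convex function on $E_b$. We apply the Moving Lemma once for each factor in \eqref{mu} with $i\ge b$, and once for the last factor. We number these steps $k=0,\dots,s-b$. Step $k$ is done separately for each product of level $b+k$ cubes in $E_{>b}$. It divides the mass of each level $b+k$ cube of $E_b$ among its subcubes, in the proportions given by \eqref{mu}, and spreads it uniformly on them. (For a cube of probability zero, we request no mass.) This proves (a).

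By (iv), step $0$ changes the function by at most $\eps^{-2}c_b$. Step $k\ge1$ changes it by at most $C\eps^{-2}\kappa^3d_b\tau_k$.

For (b), let $r_{(0)}=\eps l$, with $l$ as in (v), and let $r_{(k)}=\eps\tau_{k-1}/10$ for $k\ge1$. Let $T_k$ be the open $r_{(k)}$-neighborhood of $T$. By (i), $\ell(T)$ lies in the boxes, so by (v), $\ell(T_k)\subset\Omega$. The cubes of $E_{>b}$ used in step $k$ have side at least $l/\eps$ if $k=0$, and at least $\tau_{k-1}$ if $k\ge1$. By (i), the line crosses none of their walls during $T_k$. So on each component of $T_k$, the functions before and after step $k$ are convex functions of $t$. The Slope Estimate, with margin $r_{(k)}/2$, bounds the new second derivative on $T_{k+1}$ (or on $T$, at the last step) by the old one on $T_k$, plus an error for each component.

Before step $0$, the second derivative has mass at most $(1+C\eps)J(\Omega)$ on $T_0$, by (ii) and (iii). For $k\ge1$, the error for one component is at most $C\eps^{-2}\kappa^3d_b\tau_k/r_{(k)}$. By (ii), this component contributes at least $cd_br_{(k)}/\kappa$ to $J(\Omega)$. Since $\tau_k=\tau_{k-1}^{10}$, all these errors add up to less than $\eps J(\Omega)$.

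Let $e(\Omega)$ be the total error from step $0$. In each component of $T_0$, pick a time $t_*\in T$. By (v), the error for this component is at most
$$C\eps^{-3}c_b/l\le C\eps^3\int_{|t-t_*|\le Cl}H(v,v)\,dt .$$
The intervals $|t-t_*|<\eps l$ are disjoint, even for different patches, and $l$ lies in one of at most $L$ dyadic ranges. So the intervals of integration have overlap at most $CL/\eps$. Hence $\sum e(\Omega)\le CL\eps^2J\le\eps J$.
\end{proof}

\section{Putting the blocks back together}

In each patch, we assign a block $b(j)$ to each family $j$. Let $u_1,\dots,u_n$ be an orthonormal basis adapted to the splitting. The matrix $(e_j\cdot u_i)^2$ is doubly stochastic, so it is a convex combination of at most $n^2$ permutation matrices. The permutation with the largest coefficient assigns $\dim E_b$ families to block $b$, in such a way that $|v_{b(j)}|\ge1/(2n)$ for all $v\in V_j$.

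Let $Q'$ be a child with $p=\Prb(Y\in\G\cap Q')>0$, and let $\rho'$ be the density of $Y$ conditioned on this event. We ignore the other children. Let $Q'_1$ and $Q'_2$ be the sets of points of $Q'$ at distance at least $\eps\tau_s$ and $\eps\tau_s/2$ from its boundary. By (i), $\rho'$ is supported in $Q'_1$.

\begin{lemma}\label{child} Each child has a $K$-Lipschitz convex function $\phi'$, a function $f'\ge0$ with $f'\rho'\le\MA\phi'$, and numbers $\lambda_1,\dots,\lambda_n=e^{O(L)}$, with the following properties.

(a) Let $R=\lambda_1\cdots\lambda_nf'(Y)/p$, using the child that contains $Y$. Then
$$\E\big[\chi_\G(Y)\log(R+e^{-5L^2})\big]\ge\E\log\big(f(X)+e^{-L^2}\big)-2L^{-2\xi}.$$

(b) For any $j$-line $\ell$, summing over the children for which $\ell$ meets $Q'_2$,
$$\sum\lambda_j\big(\Cost(\phi',\ell,Q'_2)+K^{-1}\big)\le(1+C\eps)J .$$
\end{lemma}

\begin{proof} We work in one patch, with the origin at the center of $\mathcal B$. We replace the sizes $d_b$ by the much closer sizes $\Lambda_h=1$ and $\Lambda_{b-1}=1/\tau_{g_b}$. Let $\beta=\eps/\kappa$. On a child, the index $y$ of $\psi_{b,u,y}$ is fixed, and we omit it.

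\emph{The fine ending.} Let $\chi_u$ be a smooth partition of unity on $E_{<b}$, indexed by the slots and built by mollifying their indicator functions at $\eps/10$ times their side lengths. On $Q'$, define
$$\phi^0(x)=\sum_b\Lambda_b\Big(d_b^{-1}\sum_u\chi_u(x_{<b})\psi_{b,u}(x_b)+\beta|x_b|^2\Big).$$
The slots for block $b$ have sides at least $\tau_{g_b-1}$. So by Lemma \ref{refine}(a), the second derivative of the $b$-th bracket in a direction $v$ is at least $\beta|v_b|^2-\tau_{g_b-1}^{-4}|v_{<b}|^2$. Since $\Lambda_b\tau_{g_b-1}^{-4}$ is much smaller than $\beta\Lambda_{b-1}$, the function $\phi^0$ is convex. It is $\kappa^{P/20}$-Lipschitz, and we extend it to $\R^n$ with these properties. Put $\lambda_j=d_{b(j)}/\Lambda_{b(j)}$.

Let $W\subset Q'$ be a product of final cubes that meets $\G$. By (i), near $W$ each $\chi_u$ equals $0$ or $1$. There $\phi^0$ is a sum of functions of separate variables. So, up to a negligible error,
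$$\lambda_1\cdots\lambda_n\,\MA\phi^0(W)\ge(1-CL\eps)\prod\mu_b .$$
A move inside $W$ has height at most $C\kappa^3\sum\Lambda_b\tau_{g_b-b}\le\tau_{s+1}$. We use the Moving Lemma to spread the mass of each $W$ in proportion to $\rho'$. This gives $\phi'$ and $f'$, with $|\phi'-\phi^0|\le\tau_s^4$ and
\begin{equation}\label{R}
R\ge(1-CL\eps)\frac{\prod\mu_b}{\Prb(Y\in\G\cap W)}-R_{\rm err},
\end{equation}
where $R_{\rm err}\ge0$ has negligible expectation.

Let $\ell$ be a $j$-line whose direction is $b$-flat, where $b=b(j)$. Fix a point $\bar x$ of $\ell$ in the patch. Within the patch, $\ell_{<b}$ differs from $\bar x_{<b}$ by at most $\kappa^{1-P/4}$. The terms of $\phi^0$ after the $b$-th are bounded by $C\Lambda_{b+1}\kappa^4$. So along $\ell\cap Q'$,
$$\lambda_j\phi'=\sum_u\chi_u(\bar x_{<b})\psi_{b,u}(x_b)+\beta d_b|x_b|^2+\text{constant}+O(d_b\tau_s^3).$$
We apply the Slope Estimate with margin $\eps\tau_s/10$. Its error, together with $\lambda_j/K$, is at most $Cd_b\tau_s^2/\eps$. If $\ell$ meets $Q'_2$, then $Q'$ contributes at least $c\eps\tau_sd_b/\kappa$ to $J(\Omega)$. So these errors add up to at most $\eps J(\Omega)$. The term $\beta d_b|x_b|^2$ costs at most $C\eps J(\Omega)$. By Lemma \ref{refine}(b), the contribution of this patch to (b) is at most
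\begin{equation}\label{budget}
(1+C\eps)J(\Omega)+e(\Omega).
\end{equation}

\emph{The coarse ending.} Now $W=Q'$, and the child determines the slots. Let $H_b$ be the average over $W_b$ of the absolutely continuous part of $D^2\psi_{b,u}$. Then $H_b\le C\kappa^3d_b/\tau_s$. By Minkowski's inequality, $\det(\tau_sH_b+\tau_s\beta d_bI)\ge\mu_b/2$. Define
$$H'=\bigoplus_b\Lambda_b(d_b^{-1}H_b+\beta I),\qquad\lambda_j=c_0\tau_s\frac{d_{b(j)}}{\Lambda_{b(j)}}\min_{v\in V_j}H'(v,v).$$
Let $\phi'$ be the $1$-Lipschitz function that Brenier's theorem gives for $\rho'$, and let $f'=c$.

Again suppose that $\ell$ has a $b$-flat direction $v$, with $b=b(j)$. Then
$$\lambda_j\le c_0\tau_s\big(H_b(v_b,v_b)+C\beta d_b\big).$$
The children that meet $\ell$ involve boundedly many slots. We apply Lemma \ref{refine}(b) to each of these slots and average over $w$. This bounds $\sum\tau_sH_b(v_b,v_b)$ by $C(J(\Omega)+e(\Omega))$. So \eqref{budget} holds again if $c_0=c_0(n)$ is small. By Hadamard's inequality, $R\ge e^{-C_0}\prod\mu_b/p$ for a constant $C_0(n)$. This is the constant that we use in Lemma \ref{entropy}.

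\emph{The remaining lines.} For either ending, suppose that $v\in V_j$ is not $b$-flat, where $b=b(j)$. Then $|v_{<b}|>\kappa^{-P/4}$, so by (ii), $H(v,v)\ge\kappa^{P/2-1}d_b$. Each child in the sum contributes at least $\kappa^{P/3}d_b$ to $J(\Omega)$, and at most $\kappa^{P/10}d_b$ to the sum. So \eqref{budget} holds for these lines too, with $e(\Omega)=0$. Summing over the patches proves (b).

For (a), we combine our lower bounds for $R$ with Lemma \ref{entropy}, sum over the patches, and use Lemma \ref{noise}. There are $e^{O(L)}$ children, so the errors in \eqref{R} change the left side of (a) by at most $e^{5L^2-L^4+O(L)}$.
\end{proof}

\begin{proof}[End of the proof of the Weight Proposition] Each cube $Q'_1$ has side between $K^{-1}$ and $1$ in the dilated units. So in the original units its parameters $L',K'$ obey
$$L+\tfrac12L^{1-\xi}\le L'\le2L,\qquad K\le K'\le K^2 .$$
We apply the inductive hypothesis to $Q'_1,\rho',\phi',f'$, and we get weights $q'_j$. For a suitable constant $C$, define
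$$q_j(x)=(1+C\eps)^{-1}\chi_Q(x)\sum_{\text{children}}\lambda_jq'_j(x+z).$$

We check (B). Let $\gamma$ be a $j$-curve meeting $Q$, with tangent line $\ell_0$ as in Section 2. Near $Q$, we have $|\gamma-\ell_0|\le C\omega^{1/2}\le K^{-11}$ in the dilated units. So $\gamma+z$ and $\ell_0+z$ obey the hypothesis of (B) on every $Q'_1$. Also $(Q'_1)^+\subset Q'_2$. By Lemma \ref{child}(b),
$$\int q_j(\gamma(t))\,dt\le J\le g''(I),\qquad\text{where }g(t)=\Phi(\ell_0(t)+z).$$
Lemma \ref{smooth} allows us to apply \eqref{check}, and (B) follows.

We check (A). Let $\lambda=\lambda_1\cdots\lambda_n$. First consider a child with $p\ge\exp(-L^{6/5})$. For such a child,
$$e^{-5L^2}\le\lambda e^{-L'^2}/p\le e^{-L^2}.$$
When $Y\in\G\cap Q'$ we have $\rho(X)=p\rho'(Y)$. We add $\log(\lambda/p)$ to both sides of (A) for the child. Conditionally on $Y\in\G\cap Q'$, this gives
$$\E\log\Big(\frac{q_1\cdots q_n}\rho(X)+e^{-L^2}\Big)\ge\E\log(R+e^{-5L^2})-C_1-L'^{-\xi/2}-C\eps .$$
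The other children have total probability at most $e^{-L}$. Since $\E[\chi_\G R]\le e^{O(L)}$, they contribute at most $1/L$ to the left side of Lemma \ref{child}(a). These children, together with the event $Y\notin\G$, contribute at least $-2L^{-4}L^2$ to the left side of (A). So by Lemma \ref{child}(a), the left side of (A) is at least
$$\E\log\big(f(X)+e^{-L^2}\big)-C_1-\big(L+\tfrac12L^{1-\xi}\big)^{-\xi/2}-3L^{-2\xi}.$$
Finally, $L^{-\xi/2}-(L+\frac12L^{1-\xi})^{-\xi/2}\ge cL^{-3\xi/2}\ge3L^{-2\xi}$. This proves (A) and closes the induction.
\end{proof}

\begin{thebibliography}{BBBCF}
\bibitem[BBBCF]{BBBCF} J. Bennett, N. Bez, S. Buschenhenke, M. Cowling, and T. Flock, On the nonlinear Brascamp--Lieb inequality, Duke Math. J. 169 (2020), 3291--3338.
\bibitem[BCT]{BCT} J. Bennett, A. Carbery, and T. Tao, On the multilinear restriction and Kakeya conjectures, Acta Math. 196 (2006), 261--302.
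\bibitem[BG]{BG} J. Bourgain and L. Guth, Bounds on oscillatory integral operators based on multilinear estimates, Geom. Funct. Anal. 21 (2011), 1239--1295.
\bibitem[BC]{BC} S. Brazitikos and A. Carbery, Factorisation, Brascamp--Lieb and multilinear Kakeya via optimal mass transport, arXiv:2612.38910.
\bibitem[CHV]{CHV} A. Carbery, T. H\"anninen, and S. Valdimarsson, Multilinear duality and factorisation for Brascamp--Lieb-type inequalities, J. Eur. Math. Soc. 25 (2023), 2057--2125.
\bibitem[CGS]{CGS} G. Carlier, A. Galichon, and F. Santambrogio, From Knothe's transport to Brenier's map and a continuation method for optimal transport, SIAM J. Math. Anal. 41 (2010), 2554--2576.
\bibitem[F]{F} A. Figalli, \emph{The Monge--Amp\`ere Equation and Its Applications}, European Mathematical Society, 2017.
\bibitem[G1]{G1} L. Guth, The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture, Acta Math. 205 (2010), 263--286.
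\bibitem[G2]{G2} L. Guth, A short proof of the multilinear Kakeya inequality, Math. Proc. Cambridge Philos. Soc. 158 (2015), 147--153.
\bibitem[HJ]{HJ} Y. He and C. Jian, Endpoint curved Kakeya--Brascamp--Lieb inequalities and low regularity, arXiv:2612.20799.
\bibitem[S]{S} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.
\bibitem[T]{T} T. Tao, Sharp bounds for multilinear curved Kakeya, restriction and oscillatory integral estimates away from the endpoint, Mathematika 66 (2020), 517--576.
\bibitem[V]{V} C. Villani, \emph{Topics in Optimal Transportation}, American Mathematical Society, 2003.
\bibitem[Z]{Z} R. Zhang, The endpoint perturbed Brascamp--Lieb inequalities with examples, Anal. PDE 11 (2018), 555--581.
\end{thebibliography}

\end{document}
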